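\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=32mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
\large\bf Joint Numerical Radius of Non-Hermitian Random Matrices\\
and Gumbel Universality for Random Tensors
\end{center}
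\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{6mm}

\begin{center}
\begin{minipage}{0.85\textwidth}\footnotesize
{\bf Abstract}: The joint numerical radius of $k$ matrices is the largest length of the vector formed by their Rayleigh quotients at a common point. We consider $k\asymp N$ non-Hermitian $N\times N$ matrices whose entries have i.i.d.\ real and imaginary parts, distributed as a multiple of $\xi$. We prove that this radius has Gumbel fluctuations of size $1/N$, with an explicit universal centering, if and only if $t^6\PP(|\xi|>t)\to0$. The same theorem holds for real random tensors of every order $p\ge3$, with the condition $t^{2p}\PP(|\xi|>t)\to0$. It covers the injective norm and the ground state energy of all pure spherical spin glasses with species of comparable sizes. In particular, the Gumbel law of Subag and Zeitouni is universal under a necessary and sufficient tail condition. We also prove that the maximizer is completely delocalized.
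\end{minipage}
\end{center}

\section{Introduction}

Given $B_1,\dots,B_k\in\CC^{N\times N}$, each unit vector $x$ produces a point $(x^*B_1x,\dots,x^*B_kx)\in\CC^k$. These points form the {\it joint numerical range}. The largest of their lengths,
\[
r(B_1,\dots,B_k)=\max_{|x|=1}\Big(\sum_{j=1}^k|x^*B_jx|^2\Big)^{1/2},
\]
is the {\it joint numerical radius}, or Euclidean operator radius \cite{Pop}. For $k=1$ it is the classical numerical radius. If $\lambda_1$ denotes the largest eigenvalue, then
\begin{equation}\label{field}
r(B_1,\dots,B_k)=\max_{c\in\CC^k,\ |c|=1}\lambda_1\Big(\frac12\sum_j(c_jB_j+\bar c_jB_j^*)\Big).
\end{equation}
Thus $r$ is the maximum of the top eigenvalue of a matrix-valued field. It is also the maximum of a cubic form on a product of spheres.

For one matrix $A$ with independent complex entries of variance $1/N$, the numerical range converges to a disc of radius $\sqrt2$ \cite{CGLZ}; see \cite{BP} for other ensembles. Bao and Cipolloni \cite{BC} found the second term of $r(A)$, of order $(\log N/N)^{2/3}$, and showed that it is universal when all moments are finite. They asked for the fluctuations, and proposed the study of extrema of the top eigenvalue for more general matrix-valued processes. Here we determine the fluctuations of \eqref{field}, together with their exact domain of universality, when the number of parameters is comparable to $N$.

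In this regime one cannot compare Green functions at each value of the parameter, as is done in \cite{BC}. For a fixed $c$, the top eigenvalue reaches the height $r$ only on a large deviation event, and such probabilities are not universal \cite{CDG}. The problem belongs instead to the theory of random tensors of order $p\geq 3$, that is, of spherical spin glasses.

For Gaussian entries, the leading order of the maximum of a $p$-form on the sphere is known \cite{ABC,Sub}, and Subag and Zeitouni \cite{SZ} proved that its fluctuations are Gumbel. For results on the leading order on products of spheres, see \cite{McK,Kiv,DM,BS,Sto}. For non-Gaussian entries, Sawhney and Sellke \cite{SS} proved that the leading order is universal under optimal moment assumptions; heavier tails are studied in \cite{Kim}. In units where the Gumbel fluctuations have order one, the error in \cite{SS} is $N^{1-c}$ or $o(N)$. The recent papers \cite{CLS,KM} treat the expected number of critical points of non-Gaussian models, also on the exponential scale. For $p=2$, by contrast, Lee and Yin \cite{LY} characterized the Tracy--Widom law for Wigner matrices by the condition $t^4\PP(|\xi|>t)\to0$. We prove the counterpart of their theorem for every $p\ge3$.

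We treat two models together. Fix integers $p_1,\dots,p_S\ge1$ with $p=\sum_sp_s\ge3$, and fix $\kappa>0$. Let $\kappa N\le d_s\le N/\kappa$, and let $\Sp$ be the product of the unit spheres of $\R^{d_1},\dots,\R^{d_S}$. To $x=(x_1,\dots,x_S)\in\Sp$ we attach a unit tensor $m(x)$.
\begin{itemize}
\item[(R)] In the real model, $m(x)=x_1^{\otimes p_1}\otimes\dots\otimes x_S^{\otimes p_S}$.
\item[(C)] In the complex model, $S=2$, $(p_1,p_2)=(1,2)$, $\R^{d_1}=\CC^k$, $\R^{d_2}=\CC^N$, and $m(x)=x_1\otimes x_2x_2^*\in\CC^{k\times N\times N}$. We view this space as a real Euclidean space. It is the real tensor product of $\R^{2k}$ with the Hermitian matrices.
\end{itemize}
Let $X$ be a random tensor in the same space, whose real coordinates $X_I$ (its {\it entries}) are independent and satisfy
\begin{equation}\label{tail}
\E X_I=0,\qquad \E X_I^2=1,\qquad \lim_{t\to\infty}\sup_{N,I}\,t^{2p}\,\PP(|X_I|>t)=0 .
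\end{equation}
We study
\[
H_X(x)=\la X,m(x)\ra,\qquad M(X)=\max_{x\in\Sp}H_X(x).
\]
In model (R), $M(X)$ is the ground state energy of the spherical $p$-spin model if $S=1$, and the injective norm if $S=p$. In model (C), writing $X=\sqrt{2N}(A_1,\dots,A_k)$, we have $M(X)=\sqrt{2N}\,r(A_1,\dots,A_k)$.

\subsection{Main Results}
The function
\[
w(z)=\frac{(1+z)\log(1+z)-z}{z^2}=\int_0^1\frac{1-t}{1+zt}\,\dd t
\]
decreases from $1/2$ to $0$ on $(0,\infty)$. Since $p\ge3$, there are unique $\beta,z_1,\dots,z_S>0$ with
\begin{equation}\label{param}
\frac{z_s^2}{1+z_s}=\frac{p_s\beta^2}{d_s},\qquad \sum_sp_sw(z_s)=1,
\end{equation}
and they satisfy $\beta\asymp\sqrt N$, $z_s\asymp1$. Set
\begin{equation}\label{ustar}
u_*=\beta\Big(1+\sum_s\frac{p_s}{z_s}\Big)=\frac1\beta\sum_sd_s\log(1+z_s),\qquad \sigma^2=1-\sum_s\frac{p_s}{2+z_s}.
\end{equation}
The two expressions for $u_*$ agree by \eqref{param}. Jensen's inequality gives $w(z)\ge(2+2z/3)^{-1}$, so $\sigma^2\asymp1$. Finally, let
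\[
u_N=u_*+\frac1\beta\log\frac{\mathfrak c_N}{\beta},\qquad
\mathfrak c_N=\frac{\mathfrak g}{\sqrt{2\pi}\,\sigma}\prod_s\sqrt{\frac2{2+z_s}} .
\]
In model (R), $\mathfrak g=2^{-S}$ if all $p_s$ are even, and $\mathfrak g=2^{1-S}$ otherwise. In model (C), $\mathfrak g=(1+z_2)/(2\sqrt{\pi N}z_2^{3/2})$.

\begin{thm}\label{main}
Consider model (R) or (C).

(i) Under \eqref{tail}, for every $t\in\R$,
\begin{equation}\label{gumbel}
\lim_{N\to\infty}\PP\big(\beta(M(X)-u_N)\le t\big)=\exp(-e^{-t}).
\end{equation}

(ii) Under \eqref{tail}, for every $\delta>0$, with probability tending to one, all maximizers $x$ of $H_X$ satisfy $\|x\|_\infty\le N^{-1/2+\delta}$.

(iii) Suppose that the entries are independent copies of a fixed variable $\xi$ with mean zero and variance one. Then \eqref{gumbel} holds if and only if $t^{2p}\PP(|\xi|>t)\to0$ as $t\to\infty$.
\end{thm}

In model (C), the numbers $z_1$, $z_2$, $\beta_0=\beta/\sqrt N$ and $\mathfrak c_0=\sqrt N\mathfrak c_N$ depend only on $k/N$. The theorem then reads as follows.

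\begin{cor}
Let $k\asymp N$. Let the real and imaginary parts of all entries of $\sqrt{2N}A_1,\dots,\sqrt{2N}A_k$ be independent copies of $\xi$, with $\E\xi=0$ and $\E\xi^2=1$. Define $\mathcal G_N$ by
\[
r(A_1,\dots,A_k)=\frac{\beta_0}{\sqrt2}\Big(1+\frac1{z_1}+\frac2{z_2}\Big)+\frac{-\log N+\log(\mathfrak c_0/\beta_0)+\mathcal G_N}{\sqrt2\,\beta_0N}.
\]
Then $\mathcal G_N$ converges in law to a standard Gumbel variable if and only if $t^6\PP(|\xi|>t)\to0$.
\end{cor}

\begin{rem}
The entries need not have a density, a symmetric law or a Gaussian component, and only two moments are matched. To our knowledge, (i) and (ii) are new already for the spherical $3$-spin model with $\pm1$ couplings. The main content of the theorem is universality. The Gaussian case with $S=1$ is due to \cite{SZ}, and the necessity in (iii) is essentially an observation of \cite{SS}.
\end{rem}

\subsection{Proof Strategy}
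The usual Lindeberg argument replaces the maximum by a free energy, and loses a power of $N$ in doing so. We use instead a sum over the {\it local maxima} of $H_X$. If these are uniformly nondegenerate, the height of each is a smooth function of $X$. Its derivatives are bounded in terms of the coordinates of the local maximizer, with no loss from the dimension. The comparison is then accurate to $o(1/\beta)$, provided that high local maxima are delocalized and not too numerous.

Most of the work goes into proving these properties for non-Gaussian entries. We first establish them with an error $N^{2/3}$ in $\beta H_X$. For this we separate the large coordinates of $x$ and apply Lindeberg's method to the others, an idea of Sawhney and Sellke \cite{SS}. We show that large coordinates cost an amount of energy proportional to their squared length. This forces any soft direction of the Hessian to be delocalized, and nondegeneracy follows.

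We then reduce the error from $N^{2/3}$ to $N^{o(1)}$ by a self-improving comparison, in which $H_X$ is modified to reward large coordinates. As in \cite{KY}, we interpolate by mixing the laws of the entries. Our path passes through an auxiliary law with a density, so that all Taylor remainders are evaluated at one and the same tensor. This is what allows entries almost as large as $\sqrt N$.

It remains to identify the limit for Gaussian entries. We condition on a critical point and bound the field on bands around it, as in \cite{Sub2,HS}. The bound comes from an exponential form of Slepian's inequality, which Stojnic \cite{Sto} used for the unconditioned model. It leads to the equation $F'=e^{-t}F$ for the limiting distribution function.

\subsection{Notations}
Positive constants $c,C$ do not depend on $N$ and may change from line to line. An event holds {\it with very high probability} (w.v.h.p.) if its complement has probability $O(N^{-\infty})$, that is, $O(N^{-D})$ for every $D$. We fix a small $\varepsilon>0$ and put $K=N^\varepsilon$. In the expression $K^C$, the exponent $C$ depends only on $p$. We fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$.

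We write $|\cdot|$ for the Euclidean norm, $\|X\|_\inj$ for the norm of $X$ as a $p$-linear form, and $G$ for the standard Gaussian tensor. The coordinates of $x_1,\dots,x_S$ (complex in model (C)) are listed together as $x(i)$, and the labels $i$ are called {\it sites}. Each entry $I$ has $p$ sites, counted with multiplicity, and $|m(x)_I|\le\prod_{i\in I}|x(i)|$.

Besides Gaussian concentration and Slepian's inequality, we use three standard facts \cite{BLM}.
\begin{itemize}
\item (Talagrand) A convex $1$-Lipschitz function of independent variables bounded by $B$ deviates from its mean by $t$ with probability at most $Ce^{-ct^2/B^2}$.
\item (Chernoff) A sum of independent variables in $[0,B]$ with total mean at most $\mu$ exceeds $t\geq\mu$ with probability at most $(e\mu/t)^{t/B}$.
\item (Sudakov) If $\mathcal F$ is a $\varrho$-separated set and $h$ is a standard Gaussian vector, then $\varrho\sqrt{\log|\mathcal F|}\le C\,\E\max_{x\in\mathcal F}\la h,x\ra$.
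\end{itemize}

\subsection{Outline}
Section \ref{s.main} derives Theorem \ref{main} from three propositions. They are proved in Sections \ref{s.gauss}, \ref{s.coarse} and \ref{s.fine}. Section \ref{s.disc} lists some questions that we do not settle.

\section{Proof of Theorem \ref{main}}\label{s.main}

The set $\cM=m(\Sp)$ is a compact manifold, the quotient of $\Sp$ by a group of signs or by the phase of $x_2$. Critical points are counted, and separation is measured, on $\cM$. Let $T_x$ be the space of $v=(v_s)$ with $v_s\perp x_s$, normed by $\|v\|^2=\sum_sp_s|v_s|^2$. For $s=2$ in model (C), orthogonality always means complex orthogonality. We use the chart $x[v]_s=\sqrt{1-|v_s|^2}\,x_s+v_s$, $\|v\|\le1/2$, which covers a neighbourhood of $m(x)$ of radius $c$. We have
\[
m(x[v])=\big(1-\tfrac12\|v\|^2\big)m(x)+m_x'(v)+\tfrac12m_x''(v,v)+O(\|v\|^3).
\]
Here $m_x'(v)$ and $\frac12m_x''(v,v)$ are the sums of the tensors obtained by replacing one, respectively two, of the $p$ factors of $m(x)$ by the corresponding $v_s$. The map $m'_x$ is an isometry onto the tangent space of $\cM$, and $m_x''$ is orthogonal to that space and to $m(x)$. Taking derivatives at $x$ in this chart,
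\begin{equation}\label{hess}
\nabla^2H_X(x)=W_x(X)-H_X(x)\,\mathrm{Id},\qquad W_x(X)[v,v]=\la X,m_x''(v,v)\ra .
\end{equation}
Each derivative of $v\mapsto H_X(x[v])$ of fixed order has operator norm $O(\|X\|_\inj)$.

Let $\cL(B)$ be the class of tensors with independent entries of mean zero and variance one, such that $|X_I|\le B$ and $\PP(|X_I|>t)\le At^{-2p}$ for all $t>0$. All statements about $\cL(B)$ are meant for every fixed $A$, with constants depending on $A$.

\begin{lem}[Truncation]\label{trunc}
Let $\E\xi=0$, $\E\xi^2=1$ and $\PP(|\xi|>t)\le At^{-2p}$. For large $B$ one can couple $\xi$ with a variable $\xi^{[B]}\in[-B,B]$ of mean zero and variance one, so that
\[
\PP(\xi\ne\xi^{[B]})\le 2B^{-2}\,\E[\xi^2;|\xi|>B]\le CB^{-2p}.
\]
In particular, $\PP(|\xi^{[B]}|>t)\le Ct^{-2p}$, and $\E|\xi-\xi^{[B]}|^j\le CB^{j-2p}$ for $j=1,2$.
\end{lem}

\begin{proof}
Using extra randomness, enlarge $\{|\xi|>B\}$ by a part of $\{|\xi|\le2\}$ to an event of probability $2B^{-2}\E[\xi^2;|\xi|>B]$. On this event, the conditional second moment $\mu_2$ of $\xi$ is at most $B^2/2+4\le B^2$. Replace $\xi$ there by a variable with values $\pm\sqrt{\mu_2}$ and the same conditional mean.
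\end{proof}

We write $X^{[B]}$ for the entrywise truncation, and use three levels:
\[
B_1=N^{1/5},\qquad B_2=N^{(p-7/5)/(2p-1)},\qquad B_3=\theta_N\sqrt N .
\]
Here $1/\log N\le\theta_N\to0$. By \eqref{tail}, we can choose $\theta_N$ so that $\PP(X\ne X^{[B_3]})\to0$. Also, $G=G^{[K]}$ w.v.h.p.

Define the {\it depth} of a point and the weight of its large coordinates by
\[
\Delta(x)=\beta\big(u_*-H_X(x)\big),\qquad U(x)=N\sum_i|x(i)|^2\Big(1-\chi\Big(\frac{\sqrt N|x(i)|}{4K}\Big)\Big).
\]
Coordinates below $K/\sqrt N$ do not contribute to $U$, and those above $2K/\sqrt N$ contribute fully. Let $L\ge K^2$. We call a family of random tensors {\it $L$-regular} if there are constants $\eta,C,C_\varrho>0$ such that each of the following holds w.v.h.p., uniformly over the family.
\begin{itemize}
\item[(P1)] $\|X\|_\inj\le C\sqrt N$.
\item[(P2)] If $\Delta(x)\le\eta N$, then $\nabla^2\Delta(x)\ge\eta N$.
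\item[(P3)] $\Delta(x)\ge\eta U(x)-L$ for all $x$.
\item[(P4)] For all $\Lambda\ge L$, every $\varrho$-separated subset of $\{\Delta\le\Lambda\}$ has at most $e^{C_\varrho\Lambda}$ points. Here $\varrho>0$ is arbitrary but fixed.
\end{itemize}
The family {\it has exponent $\ell$} if it is $N^\ell K^C$-regular.

\begin{pro}[Gaussian Case]\label{p.gauss}
The tensor $G$ satisfies \eqref{gumbel}. It also satisfies (P1) and (P2) w.v.h.p.
\end{pro}

\begin{pro}[Coarse Regime]\label{p.coarse}
The tensor $G$ has exponent $0$, and the class $\cL(B_2)$ has exponent $2/3$.
\end{pro}

\begin{pro}[Fine Regime]\label{p.fine}
Let $B'\in\{B_1,B_2,B_3\}$. Suppose that $\cL(B')$ has exponent $\ell\le2/3$, and let $\varpi\ge0$ satisfy $B'N^{1/2-p(1-\ell)/2}\le N^{\varpi}$.

(i) The class $\cL(B')$ has exponent $3\varpi$.

(ii) If $\cL(B_1)$ has exponent $0$, then $\cL(B')$ has exponent $\max(1/5,2\varpi)$.
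\end{pro}

We also need two deterministic lemmas.

\begin{lem}[Stability]\label{stab}
Suppose that $X$ satisfies (P1)--(P4), that $\|V\|_\inj=o(\sqrt N)$, and that $\beta|H_V(x)|\le L+o(1)U(x)$ for all $x$. Then $X+V$ satisfies (P1)--(P4), with other constants and with $2L$ in place of $L$. This applies in particular if $V$ has at most two nonzero entries, each bounded by $2B_3$.
\end{lem}

\begin{proof}
The depth and its Hessian change by $o(N)$, which gives (P1) and (P2). The new depth is at least $\Delta-L-\eta U/2$. By (P3), this is at least $\eta U/2-2L$ and at least $(\Delta-3L)/2$. These bounds give (P3) and (P4). In the last case of the lemma, $\beta|H_V|\le C\theta_NN\|x\|_\infty^2\le C\theta_N(K^2+U)$.
\end{proof}

Put $\Delta^a=\Delta-aU$ and
\[
\omega_I(x)=\sqrt N\prod_{i\in I}\big(|x(i)|+N^{-1/2}\big).
\]

\begin{lem}[Derivatives of critical values]\label{deriv}
Assume (P1) and (P2). There are constants $a_0,\varrho_0>0$ with the following property for $0\le a\le a_0$. If $\Delta^a(x)\le3\eta N/4$, then $v\mapsto\Delta^a(x[v])$ has Hessian at least $\eta N/2$ on $\|v\|\le2\varrho_0$. Hence the critical points of $\Delta^a$ below this level are $\varrho_0$-separated local minima, and they move smoothly with $X$. For such a point $x=x(X)$ and every $j\ge1$,
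\begin{equation}\label{e.deriv}
\big|\partial_{I_1}\cdots\partial_{I_j}\big[\Delta^a(x(X))\big]\big|\le C_j\,\omega_{I_1}(x)\cdots\omega_{I_j}(x),\qquad \partial_I=\partial/\partial X_I.
\end{equation}
\end{lem}

\begin{proof}
We have $0\le U\le SN$ and $|\nabla U|\le CN$. For $l\ge2$, the $l$-th derivative of $U$ has operator norm $O(N^{l/2})$, because $U$ is a sum over sites. The same bounds hold in the chart. The first claim now follows from (P2), since the third derivative of $\Delta$ is $O(N)$.

Let $f(v,t)$ be the value of $\Delta^a$ at $x[v/\sqrt N]$ after adding $t_l/\omega_{I_l}(x)$ to the entry $I_l$, for $l\le j$. At $(0,0)$ we have $\nabla_vf=0$ and $\nabla_v^2f\ge\eta/2$, and all higher derivatives in $v$ are $O(1)$. The function $f$ is affine in $t$, with coefficients $-\beta\, m(x[v/\sqrt N])_{I_l}/\omega_{I_l}(x)$. Every derivative of a coordinate of $x[v/\sqrt N]$ is $O(N^{-1/2})$. So these coefficients and all their derivatives are $O(1)$ at $v=0$. All these bounds are in operator norm. Differentiating $\nabla_vf(v(t),t)=0$ repeatedly shows that the derivatives of $v(t)$ at $0$ are $O(1)$. The same is then true for $f(v(t),t)$, which is \eqref{e.deriv}.
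\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1: $\cL(B_3)$ has exponent $0$.} For $\ell\le2/3$,
\[
\tfrac12-\tfrac p2(1-\ell)\le\tfrac32\ell-1-\tfrac{p-3}6 .
\]
For $\cL(B_1)$, Proposition \ref{p.fine}(i) therefore replaces $\ell$ by $3(\frac32\ell-\frac45)_+$. Starting from Proposition \ref{p.coarse}, we obtain the exponents $\frac23,\frac35,\frac3{10},0$. Next, $B_2\le N^{0.32+(p-3)/6}$. So for $\cL(B_2)$, part (ii) replaces $\ell$ by $\max(\frac15,3\ell-1.36)$. This gives the exponents $\frac23$, $0.64$, $0.56$, $0.32$.

Now let $X\in\cL(B_3)$ and $V=X-X^{[B_2]}$. Put $\Sigma_i=\sum_{I\ni i}|V_I|$. By Lemma \ref{trunc}, $\E\Sigma_i\le CN^{p-1}B_2^{1-2p}=CN^{2/5}$. Since $|V_I|\le2\theta_N\sqrt N$ and $\theta_N\to0$, Chernoff's bound gives, w.v.h.p.,
\[
\max_i\Sigma_i\le\sqrt{\theta_NN},\qquad \sum_i\Sigma_i\le CN^{7/5}.
\]
A product of $p\ge3$ numbers in $[0,1]$ is at most the sum of their cubes. Hence $\|V\|_\inj\le C\max_i\Sigma_i=o(\sqrt N)$, and
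\[
\beta|H_V(x)|\le C\sqrt N\sum_i\Sigma_i|x(i)|^3\le CK^3N^{2/5}+o(1)U(x).
\]
By Lemma \ref{stab}, $\cL(B_3)$ has exponent $2/5$. For this class, Proposition \ref{p.fine}(i) replaces $\ell$ by $3(\frac32\ell-\frac12)_+$. This gives the exponents $\frac25,\frac3{10},0$.

{\bf Step 2: comparison.} We may assume that $X\in\cL(B_3)$. Call a tensor {\it good} if it satisfies (P1)--(P4) with $L=K^C$ and $\varrho=\varrho_0$. By Step 1 and Lemma \ref{stab}, we can fix the constants so that the following holds. W.v.h.p., a tensor of $\cL(B_3)$ remains good when any two entries are given arbitrary values in $[-B_3,B_3]$. Define
\[
Z=1+\sum_{x:\,\nabla\Delta(x)=0}\chi\Big(\frac{\Delta(x)}{\eta N}\Big)e^{L^2(L-\Delta(x))},\qquad F=L^{-2}\log Z-L .
\]
By Lemma \ref{deriv}, $Z$ is smooth near every good tensor. By (P4), there are at most $e^{CL}$ terms with $\Delta\le2L$. The other terms contribute $O(N^{-\infty})$ to $Z$ and to its derivatives of any fixed order. Thus, for good tensors,
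\begin{equation}\label{soft}
F=\max\big\{\beta(M(X)-u_*),-L\big\}+O(1/L).
\end{equation}
By (P3), every point with $\Delta(x)\le2L$ satisfies
\begin{equation}\label{deloc}
\|x\|_\infty\le K^CN^{-1/2},\qquad \omega_I(x)\le K^CN^{-(p-1)/2}.
\end{equation}
Let $\psi$ be smooth with compactly supported derivative, and put $\Phi=\psi(F-\beta(u_N-u_*))$. Set $\Phi=0$ where the sum defining $Z$ has infinitely many nonzero terms. For good tensors, \eqref{e.deriv} and \eqref{deloc} give
\begin{equation}\label{dphi}
|\partial_{I_1}\cdots\partial_{I_j}\Phi|\le K^CN^{-j(p-1)/2},\qquad 1\le j\le6 .
\end{equation}
Below, derivatives of $\Phi$ are set to zero at tensors that are not good.

Replace the entries of $X$ one at a time by those of an independent $Y=G^{[K]}$. All intermediate tensors lie in $\cL(B_3)$, and their entries have bounded fourth moments. Taylor's formula gives
\[
|\E\Phi(X)-\E\Phi(Y)|\le C\sum_I\big|\E\,\partial_I^3\Phi(X^{(I)})\big|+K^CN^{p-2(p-1)},
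\]
where $X^{(I)}$ is the intermediate tensor with the entry $I$ set to zero. If $p\ge4$, the right side is at most $K^CN^{-1/2}$ by \eqref{dphi}.

If $p=3$, some site $i$ occurs an odd number of times in $I$. Let $\mathsf s$ reverse the sign of every entry in which $i$ occurs an odd number of times. This corresponds to the substitution $x(i)\to-x(i)$, so it preserves $\Phi$ and the set of good tensors. Hence $\partial_I^3\Phi\circ\mathsf s=-\partial_I^3\Phi$. The laws of $X^{(I)}$ and $\mathsf sX^{(I)}$ differ in $O(N^2)$ entries, whose first two moments agree. A second replacement, using \eqref{dphi} with $j=6$, gives
\[
2\big|\E\,\partial_I^3\Phi(X^{(I)})\big|=\big|\E\,\partial_I^3\Phi(X^{(I)})-\E\,(\partial_I^3\Phi)(\mathsf sX^{(I)})\big|\le K^CN^{-4}.
\]
In all cases, $|\E\Phi(X)-\E\Phi(Y)|\le K^CN^{-1/2}$, which tends to zero for small $\varepsilon$. Since $\beta(u_N-u_*)=O(\log N)=o(L)$, part (i) follows from \eqref{soft} and Proposition \ref{p.gauss}. In particular, $\min\Delta\le 2L$ with probability tending to one. Part (ii) follows from \eqref{deloc}, because $\varepsilon$ is arbitrarily small.

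{\bf Step 3: necessity.} Suppose that $t^{2p}\PP(|\xi|>t)\ge c$ along a sequence $t\to\infty$. Fix a large $R$ and let $N=\lfloor t^2/R^2\rfloor$. At least $cN^p$ entries have pairwise distinct sites. With probability at least $c(R)>0$, one of them exceeds $t\ge R\sqrt N$ in modulus. Condition on the first such entry $I$. With conditional probability at least $1/2$, the boundedly many other entries on the sites of $I$ are $O(1)$. Some $x\in\Sp$ supported on these sites has $X_Im(x)_I\ge p^{-p/2}|X_I|$. So $M(X)\ge p^{-p/2}R\sqrt N-C$ with probability at least $c(R)/2$. For large $R$ this contradicts \eqref{gumbel}.
\end{proof}

\section{Gaussian Case: Proof of Proposition \ref{p.gauss}}\label{s.gauss}

\subsection{Bands}
Fix $e\in\Sp$. After adjusting the phase of $x_2$ in model (C), write
\begin{equation}\label{band}
x_s=q_se_s+\sqrt{1-q_s^2}\,y_s,\qquad q_s\in[-1,1],\quad y_s\perp e_s,\quad |y_s|=1 .
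\end{equation}
Put
\[
Q=\prod_sq_s^{p_s},\qquad Q_s=q_s^{p_s-1}\prod_{t\ne s}q_t^{p_t},\qquad D_s'=p_s(1-q_s^2)Q_s^2 .
\]
Since $p\ge3$, we have $|Q|\le|q|^3$ and $|Q_s|\le|q|^2$.

Expand $m(x)$ according to the number $j_s$ of factors $y_s$:
\[
m(x)=\sum_{\mathbf j}c_{\mathbf j}\bigotimes_sm_{s,j_s}(y_s).
\]
Here the $m_{s,j}(y_s)$ are unit vectors, lying in orthogonal subspaces for different $j$. The weights $c_{\mathbf j}^2$ are the law of independent binomial variables with parameters $(p_s,1-q_s^2)$. We have $\la m_{s,j}(y_s),m_{s,j}(y_s')\ra=\la y_s,y_s'\ra^j$, except that it equals $|y_2^*y_2'|^2$ for $s=j=2$ in model (C). In every case it is at least $1-\frac j2|y_s-y_s'|^2$.

We call $\sum_sj_s$ the {\it degree}. The weights in degrees $0$ and $1$ are $Q^2$ and $D_1',\dots,D_S'$. Let $Y_q(y)$ be the part of $H_G(x)$ of degree at least two. We use the inequality $1-\prod t_s\le\sum(1-t_s)$ for $t_s\in[-1,1]$, and obtain
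\begin{equation}\label{cov}
\begin{gathered}
\E Y_q(y)^2=\mathsf v:=1-Q^2-\sum_sD_s',\\
\E(Y_q(y)-Y_q(y'))^2\le\sum_sD_s|y_s-y_s'|^2,\qquad D_s:=p_s(1-q_s^2)-D_s' .
\end{gathered}
\end{equation}

\begin{lem}\label{slep}
Let $Y$ be a continuous centered Gaussian field on a compact subset of $\Sp$, with constant variance $\mathsf v$ and $\E(Y(y)-Y(y'))^2\le\sum_sD_s|y_s-y'_s|^2$. For all $\mu,\alpha_s>0$ and $f_s\in\R^{d_s}$,
\[
2\log\E\, e^{\mu\max_y(Y(y)+\la f,y\ra)}\le\mu^2\mathsf v+\sum_s\Big(\frac{\mu^2}{\alpha_s}+d_s\log(1+\alpha_sD_s)+\alpha_s|f_s|^2\Big).
\]
\end{lem}

\begin{proof}
Let $g\in\R$ and $h_s\in\R^{d_s}$ be independent standard Gaussians. The fields $Y+(\sum_s D_s)^{1/2}g$ and $\sum_s\sqrt{D_s}\la h_s,y_s\ra+\sqrt{\mathsf v}\,g$ have equal variances, and the first has smaller increments. By Slepian's inequality, which allows a deterministic shift, the expectation in the lemma is at most
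\[
e^{\mu^2(\mathsf v-\sum_s D_s)/2}\prod_s\E\, e^{\mu|\sqrt{D_s}h_s+f_s|}.
\]
In each factor, use $2\mu t\le\frac{\alpha_s}{1+\alpha_sD_s}t^2+\mu^2(\alpha_s^{-1}+D_s)$ and compute the Gaussian integral.
\end{proof}

For $H_G$ itself, take $\mathsf v=1$, $D_s=p_s$ and $\alpha_s=z_s/p_s$. By \eqref{ustar},
\begin{equation}\label{lap}
\E\, e^{\beta(M(G)-u_*)}\le1 .
\end{equation}
Applied to model (R) with $S=p$, this also gives (P1); in model (C) we treat real and imaginary parts separately.

\begin{lem}\label{l.band}
With $\mu=\beta/(1+|Q|)$, we have
\[
\mu^{-1}\log\E\, e^{\mu\max_yY_q(y)}\le(1-|Q|)\big(u_*-c\sqrt N|q|^2\big).
\]
\end{lem}

\begin{proof}
The law of $Y_q$ depends only on the $q_s^2$, and $Y_q=0$ if $|Q|=1$. So assume $q_s\ge0$ and $Q<1$. Put
\[
r_s=\sqrt{1+z_s},\qquad \rho_s=\frac{r_s+Q}{1+Qr_s},\qquad \zeta_s=\rho_s^2-1\in(0,z_s].
\]
Then $(1-Q\rho_s)^2/\zeta_s=(1-Q^2)/z_s$. Since $q_sQ_s=Q$,
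\[
\frac{D_s}{\zeta_s}-D_s'=p_s\frac{(1-Q\rho_s)^2-(q_s-\rho_sQ_s)^2}{\zeta_s}\le\frac{p_s}{z_s}\Big(1-Q^2-(q_s-\rho_sQ_s)^2\Big).
\]
Moreover, $\frac{\rho_s-1}{\rho_s+1}=\frac{1-Q}{1+Q}\cdot\frac{r_s-1}{r_s+1}$. The series of $\log\rho=2\operatorname{artanh}\frac{\rho-1}{\rho+1}$ has positive coefficients. Keeping the gain in its cubic term, we get
\[
\log(1+\zeta_s)\le\frac{1-Q}{1+Q}\log(1+z_s)-cQ(1-Q).
\]
Apply Lemma \ref{slep} with $f=0$ and $\alpha_s=\zeta_s/D_s$, letting $\alpha_s\to\infty$ if $D_s=0$. Both expressions in \eqref{ustar} appear, and we obtain
\[
\frac2\mu\log\E\, e^{\mu\max Y_q}\le2(1-Q)u_*-c\sqrt N\Big(Q(1-Q)+\sum_s(q_s-\rho_sQ_s)^2\Big).
\]
The claim follows from $q_s^2\le(q_s-\rho_sQ_s)^2+2r_sQ$.
\end{proof}

Write $W=W_e(G)$. Take $x=e[tv]$ with $\|v\|=1$ and the lengths $|v_s|$ prescribed. As $t\to0$, we have $1-Q=t^2/2+O(t^4)$ and $Y_q=\frac{t^2}2W[v,v]+O(t^3|G|)$. So Lemma \ref{l.band} and Jensen's inequality give $\E\max_vW[v,v]\le u_*-c\sqrt N$. Now take a net of small constant mesh for the lengths $|v_s|$, and use Gaussian concentration and $\|W\|\le C\|G\|_\inj$. For some constant $c_0>0$,
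\begin{equation}\label{gap}
\PP\big(\lambda_1(W)>u_*-2c_0\sqrt N\big)\le e^{-cN}.
\end{equation}

\subsection{The intensity of critical values}
Write $G=G^\parallel+G^\perp$, where $G^\parallel$ is the projection onto the span of $m(e)$ and the tangent space at $m(e)$. Then $W=W_e(G^\perp)$ and $H_{G^\perp}(x)=Y_q(y)$. Rotations of the $x_s$ (unitary for $x_2$ in model (C)) act transitively on $\cM$ and preserve the law of $G$. Let $n=\dim\cM$. For a nonnegative function $\Psi(x,X)$ invariant under these rotations, the Kac--Rice formula reads
\begin{equation}\label{KR}
\E\sum_{x:\,\nabla H_G(x)=0}\Psi(x,G)=\int\varphi_0(u)\,\E\big[|\det(u-W)|\,\Psi(e,um(e)+G^\perp)\big]\dd u ,
\end{equation}
where $\varphi_0(u)=\mathrm{Vol}(\cM)(2\pi)^{-(n+1)/2}e^{-u^2/2}$. This is the area formula for the map from the normal bundle of $\cM$ to the ambient space, whose Jacobian is given by \eqref{hess}.

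\begin{lem}\label{intens}
If $u-u_*\to0$, then $\varphi_0(u)\,\E\det(u-W)=(1+o(1))\,\mathfrak c_N\,e^{\beta(u_*-u)}$.
\end{lem}

\begin{proof}
Use an orthonormal basis of $T_e$ adapted to the $S$ spheres, and let $n_s$ be the size of block $s$. In model (R), the entries of $W$ are independent up to symmetry. The off-diagonal ones have variance $1$ between blocks, and $1-1/p_s$ within block $s$. So $\E\det(u-W)$ is a sum over partial matchings, with edge weights $-\E W_{ij}^2$. By Wick's formula,
\begin{equation}\label{det}
\E\det(u-W)=\E\prod_sp_s^{-n_s/2}R_s\big(\sqrt{p_s}(u+\ii g_0)+g_s\big),\qquad R_s(\xi)=\xi^{d_s-1},
\end{equation}
where $g_0,\dots,g_S$ are independent standard Gaussians.

In model (C), the first diagonal block is zero, and the off-diagonal block is as before. The second diagonal block is the real form of an independent GUE matrix $\mathcal H$ of size $N-1$, with $\E|\mathcal H_{ij}|^2=1$. Diagonalizing $\mathcal H$, the same argument gives
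\[
\E\det(u-W)=\E\,(u+\ii g_0+g_1)^{d_1-1}\det(u+\ii g_0+g'-\mathcal H)^2 .
\]
The duality of Br\'ezin and Hikami \cite{BH} states that $\E\det(y-\mathcal H)^2=\E\det(y+\ii\mathcal H_2)^{N-1}$, where $\mathcal H_2$ is a $2\times2$ GUE matrix with the same normalization. In law, $\det(y+\ii\mathcal H_2)=(y+\ii g''/\sqrt2)^2+|\mathbf g|^2/2$, where $g''\in\R$ and $\mathbf g\in\R^3$ are standard Gaussians. The variable $g'+\ii g''/\sqrt2$ has the same moments as $g_2/\sqrt2$. Hence \eqref{det} holds with $R_2(\xi)=(\xi^2+|\mathbf g|^2)^{N-1}$.

We have $\mathrm{Vol}(\cM)=\mathfrak g_0\prod_sp_s^{n_s/2}|S^{d_s-1}|$, with $\mathfrak g_0=\mathfrak g$ in model (R) and $\mathfrak g_0=1/(2\pi)$ in model (C). Move the contour of $y=u+\ii g_0$ to $y=\beta+\ii t$. This gives
\begin{gather*}
\varphi_0(u)\,\E\det(u-W)=\frac{\mathfrak g_0}{2\pi}\int_\R e^{y^2/2-yu}\prod_sP_s(y)\,\dd t,\\
P_s(y)=\frac{|S^{d_s-1}|}{(2\pi)^{(n_s+1)/2}}\,\E\int_\R R_s(\xi)\,e^{-(\xi-\sqrt{p_s}y)^2/2}\,\dd\xi .
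\end{gather*}
Consider a factor with $R_s(\xi)=\xi^{d-1}$, where $d=d_s$, and write $r=r_s$. By \eqref{param}, $\sqrt{p_s}\beta=\sqrt d(r-1/r)$. The substitution $\xi=\sqrt d\,r+\zeta$ and Stirling's formula give
\[
P_s(y)=\frac{1+o(1)}{\sqrt\pi}\,r^{d-1}e^{p_s\beta^2/(2z_s)+\ii tp_s\beta/z_s}\int\Big(1+\frac\zeta{\sqrt d\,r}\Big)^{d-1}e^{-\sqrt d\zeta/r-(\zeta-\ii\sqrt{p_s}t)^2/2}\,\dd\zeta ,
\]
with $o(1)$ independent of $t$. Integrate along $\zeta=\zeta_0+\ii\sqrt{p_s}\,t\,r^2/(1+r^2)$, $\zeta_0\in\R$. By $\log|1+a|\le\operatorname{Re}a+|a|^2/2$, the integrand is at most
\[
\exp\Big(-\frac{1-r^{-2}}2\zeta_0^2+|\zeta_0|+\frac{p_st^2}{2(2+z_s)}\Big)
\]
in modulus. Pass to a subsequence along which all $z_s$ converge. The integrand tends to $\exp(-\zeta^2/(2r^2)-(\zeta-\ii\sqrt{p_s}t)^2/2)$, whose integral is
\[
r\sqrt{\frac{2\pi}{2+z_s}}\,\exp\Big(\frac{p_st^2}{2(2+z_s)}\Big).
\]
For the second factor in model (C), the prefactor is multiplied by $\sqrt{2\pi}/(\sqrt d\,r)$. The bound and the limit are both multiplied by $e^{|\mathbf g|^2/(2r^2)}$, whose mean is $(1-r^{-2})^{-3/2}$. These factors turn $\mathfrak g_0$ into $\mathfrak g$.

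By \eqref{ustar}, the large factors and the phases combine to $e^{(\beta+\ii t)(u_*-u)}$. The remaining integrand is dominated by $Ce^{-\sigma^2t^2/2}$. Dominated convergence proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.gauss}]
Let $J_u=\prod_j\max(|u-\lambda_j(W)|,c_0\sqrt N)\ge|\det(u-W)|$. The linear map $G\mapsto W$ is $O(1)$-Lipschitz for the Hilbert--Schmidt norm. The gradient of $\log J_u$ in $W$ has operator norm $O(N^{-1/2})$. So $\log J_u$ is an $O(1)$-Lipschitz function of $G$, and Gaussian concentration gives
\begin{equation}\label{J2}
\E J_u^2\le C(\E J_u)^2 .
\end{equation}
For $u\ge u_*-c_0\sqrt N$, we have $J_u=\det(u-W)$ outside the event in \eqref{gap}. Hence $\E J_u=(1+o(1))\E\det(u-W)$.

{\bf Nondegeneracy.} For $u=O(\sqrt N)$, both $\log J_u$ and $\log\varphi_0(u)$ are $O(\sqrt N)$-Lipschitz in $u$. Consider the critical points $x$ with $|\Delta(x)|\le\eta N$ and $\lambda_1(W_x(G))>u_*-2c_0\sqrt N$. By \eqref{gap}, \eqref{KR}, \eqref{J2} and Lemma \ref{intens}, their expected number is at most $N^Ce^{C\eta N-cN}$. Also, $\Delta\ge-K$ everywhere w.v.h.p., by \eqref{lap}. So for small $\eta$, w.v.h.p., all critical points with $\Delta\le\eta N$ have $\nabla^2\Delta\ge cN$, with $c$ independent of $\eta$.

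Every component of $\{\Delta\le\eta N\}$ contains such a point $x$. By (P1), $\Delta(x[v])\ge-K+cN\|v\|^2$ for $\|v\|\le c$. Hence the component lies within $C\sqrt\eta$ of $x$. The least eigenvalue of $\nabla^2\Delta$ is an $O(N)$-Lipschitz function of the point, so (P2) follows for small $\eta$.

{\bf The conditioned field.} Let $\beta|u-u_*|\le\log^2N$ and $\tau=N^{-0.45}$. The tensor $um(e)+G^\perp$ defines the field $uQ+Y_q(y)$. We claim that w.v.h.p.\ this field is at most $u$ wherever $|q|>\tau$. Since $Q=\la m(x),m(e)\ra$, the claim for $Q\ge1-c$ follows from Taylor's formula at $e$, from \eqref{gap}, and from $\|G^\perp\|_\inj\le\|G\|_\inj+|G^\parallel|\le C\sqrt N$. For $Q\le1-c$, use Lemma \ref{l.band}, Markov's inequality and a net of polynomial size for $q$. W.v.h.p., for all such $q$,
\[
uQ+\max_yY_q(y)\le u-c\sqrt N|q|^2+CN^{-1/2}\log^2N .
\]
This proves the claim.

Next, let $M_0$ be the maximum of $H_{G^\perp}$ over $\{|q|\le\tau\}$. We show that w.v.h.p.
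\begin{equation}\label{M0}
|M_0-M(G)|\le N^{-4/5}.
\end{equation}
A maximizer for $M_0$ can be chosen independent of $G^\parallel$. At that point $H_{G^\parallel}$ has variance $Q^2+\sum_sD_s'\le C\tau^4$. This gives $M(G)\ge M_0-N^{-4/5}$.

For the other direction, let $\hat x$ maximize $H_G$. It is a.s.\ unique on $\cM$, with $\nabla M(G)=m(\hat x)$, because the convex function $M$ is differentiable almost everywhere. By invariance we may take $e$ uniform on $\Sp$ and independent of $G$. Then $|q(\hat x)|\le\tau$ w.v.h.p., and $\E|q(\hat x)|^2\le C/N$. Computing the terms of degree $0$ and $1$ gives
\[
|H_{G^\parallel}(\hat x)|\le C|Q|\,\|G\|_\inj+C|q|^{p-1}\max|G(e,\dots,\hat x,\dots,e)|.
\]
Here $G$ is viewed as a $p$-linear form, and exactly one factor of $m(e)$ is replaced by the corresponding factor of $m(\hat x)$. For $p\ge4$, the right side is $O(\sqrt N\tau^3)$. For $p=3$, given $G$, the last term involves a bilinear form in two factors of $m(e)$, with matrix of norm $O(\sqrt N)$. Its mean over $e$ is zero if the factors come from different spheres. Otherwise its mean is at most $C/N$ times the length of a partial trace of $G$, and so is $O(1)$ w.v.h.p. By concentration on the sphere, the form is $O(\log N)$ w.v.h.p. This proves \eqref{M0}.

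On $\{|q|\le\tau\}$ we have $|uQ|\le N^{-4/5}$. Therefore, w.v.h.p.,
\begin{equation}\label{sand}
\mathbf 1\{M(G)\le u-2N^{-4/5}\}\le\mathbf 1\{M(um(e)+G^\perp)\le u\}\le\mathbf 1\{M(G)\le u+2N^{-4/5}\}.
\end{equation}

{\bf The differential equation.} The form $W_e(m(x))$ has bounded rank and norm $O(|q(x)|)$. Hence $|\la\nabla_G J_u,m(x)\ra|\le CN^{-1/2}|q(x)|J_u$. Let $G_t=tG+\sqrt{1-t^2}G'$, with $G'$ an independent copy of $G$. Recall the Gaussian identity $\mathrm{Cov}(f_1,f_2)=\int_0^1\E\la\nabla f_1(G),\nabla f_2(G_t)\ra\dd t$. For a fixed Lipschitz function $\psi$, it gives
\begin{equation}\label{decor}
\big|\mathrm{Cov}\big(J_u,\psi(\beta(M(G)-u))\big)\big|\le C\int_0^1\E\big[J_u|q(\hat x(G_t))|\big]\dd t\le CN^{-1/2}\,\E J_u ,
\end{equation}
where we used \eqref{J2}.

Let $F_N$ be the distribution function of $\beta(M(G)-u_N)$. Apply \eqref{KR} with $\Psi$ restricted to global maximizers. For $u=u_N+t/\beta$ in the range above, Lemma \ref{intens} gives, uniformly,
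\[
F_N'(t)=e^{-t}\Big(\frac{\E[J_u\,\mathbf 1\{M(um(e)+G^\perp)\le u\}]}{\E J_u}+o(1)\Big).
\]
So the $F_N$ are locally equicontinuous. With \eqref{lap}, we also get $1-F_N(t)\le e^{-t}+o(1)$ for fixed $t$. By \eqref{sand} and \eqref{decor}, the ratio lies between $F_N(t-\delta)-o(1)$ and $F_N(t+\delta)+o(1)$, for every fixed $\delta>0$. Every limit point $F$ therefore solves $F'=e^{-t}F$ with $F(\infty)=1$. Thus $F(t)=\exp(-e^{-t})$.
\end{proof}

\section{Coarse Regime: Proof of Proposition \ref{p.coarse}}\label{s.coarse}

Throughout this section, either $X\in\cL(B_2)$ and $L=N^{2/3}K^C$, or $X=G$ and $L=K^2$. Note that $B_2\le N^{1/2-c}$.

\begin{lem}\label{cost}
For each deterministic $b\in\bigoplus_s\R^{d_s}$ with $|b|\le N$, w.v.h.p.\ (uniformly in $b$),
\[
\beta\la b,x\ra-\Delta(x)\le-cU(x)+C|b|^2+L\qquad\text{for all }x\in\Sp .
\]
\end{lem}

\begin{proof}
Let $T$ be the set of sites with $|x(i)|>K/\sqrt N$. Write $x$ as in \eqref{band}, with $q_s\ge0$, with $e_s$ supported on $T$, and with $y_s$ supported off $T$. If $T$ contains no site of sphere $s$, put $q_s=0$ and $e_s=0$. Then $U(x)\le N|q|^2$ and $|T|\le N|q|^2/K^2$.

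At a cost $o(1)$, we restrict $q$, $e$ and $y$ to nets of mesh $N^{-10p}$, keeping $|T|\le2N|q|^2/K^2$ and $|x(i)|\le2K/\sqrt N$ off $T$. There are at most $N^{C(l+1)}$ triples $(T,q,e)$ with $|T|=l$, and at most $N^{CN}$ points $y$. The terms of degree $j$ in $H_X$ involve only the entries with exactly $j$ sites off $T$. The terms of degree at most one are
\[
Q\la X,m(e)\ra+\sum_s\sqrt{D_s'}\,\la\xi_s,y_s\ra ,
\]
where $\xi_s=\xi_s(X)$ is, up to an isometry, an orthogonal projection of $X$ of rank at most $d_s$.

{\bf Degrees zero and one.} We claim that w.v.h.p., uniformly over all $(T,e)$ in the net,
\begin{equation}\label{sparse}
|\la X,m(e)\ra|=o(\sqrt N),\qquad|\xi_s|\le\sqrt{d_s}+o(\sqrt N).
\end{equation}
There are at most $\exp(CNK^{-2}\log N)$ such pairs. For $G$, the claim follows from Gaussian concentration. For $X^{[K^{1/3}]}$, it follows from Talagrand's inequality with $t=\sqrt NK^{-1/3}$, since $\E|\xi_s|^2\le d_s$. It remains to show that $V=X-X^{[K^{1/3}]}$ has $\|V\|_\inj=o(\sqrt N)$ w.v.h.p.

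We argue as in \cite{NDT}, and may assume that $V$ is real. Let $\alpha$ be the largest Euclidean length of a fiber of $V$, that is, of a vector obtained by fixing $p-1$ indices. Call a unit vector flat if its nonzero coordinates have equal modulus. By summation by parts, every unit vector is a combination of flat ones with total coefficient $O(\sqrt{\log N})$. Symmetrize $V$ by random signs. Given $V$, its symmetrization evaluated at $p$ flat vectors with largest support size $l$ is sub-Gaussian with variance proxy $\alpha^2/l$. There are at most $N^{Cl}$ such tuples. Hence $\E\|V\|_\inj\le(\log N)^C\,\E\alpha$. Lemma \ref{trunc} and Chernoff's bound give $\E\alpha^2\le C(N/K+B_2^2\log N)$. So $\E\|V\|_\inj=o(\sqrt N)$, and Talagrand's inequality completes the proof of \eqref{sparse}.

{\bf Higher degrees, Gaussian entries.} Fix $(T,q,e)$. Condition on the entries with at most one site off $T$, and assume \eqref{sparse} for this $(T,e)$. Suppose first that the remaining entries are Gaussian. Apply Lemma \ref{slep} and \eqref{cov} with
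\[
\mu=\beta,\qquad f_s=\sqrt{D_s'}\,\xi_s+\sqrt{1-q_s^2}\,b_s,\qquad\frac1{\alpha_s}=D_s'+\frac{p_s(1-q_s^2/2)}{z_s}.
\]
Then $\alpha_s=O(1)$, and $|f_s|^2\le d_sD_s'+o(N)|q|^2+C\sqrt N|q||b|+|b|^2$. Since $D_s+D_s'\le p_s(1-q_s^2/2)$,
\[
\log(1+\alpha_sD_s)+\alpha_sD_s'\le\log\frac{1+\alpha_sD_s}{1-\alpha_sD_s'}\le\log(1+z_s).
\]
Also $\mathsf v+\sum_sD_s'\le1$. By \eqref{ustar}, the main terms in Lemma \ref{slep} sum to at most $2\beta u_*-\sum_s\beta^2p_sq_s^2/(2z_s)$. The terms of $\beta(H_X(x)+\la b,x\ra)$ that do not depend on $y$ are at most $o(N)|q|^2+\beta|q||b|$. Young's inequality now gives, for the conditional expectation,
\begin{equation}\label{cond}
\log\E\exp\max_y\big(\beta\la b,x\ra-\Delta(x)\big)\le-cN|q|^2+C|b|^2 .
\end{equation}

{\bf Higher degrees, general entries.} For $\gamma\ge1$, let
\[
\Theta=\Big(\sum_ye^{\gamma(\beta\la b,x\ra-\Delta(x))}\Big)^{1/\gamma}.
\]
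Then $\log\Theta$ is within $CN\gamma^{-1}\log N$ of the maximum in \eqref{cond}. Let $I$ have at least two sites off $T$, and put $a_I=\beta\max_y|m(x)_I|$. We have $|\partial_I\log\Theta|\le a_I$ and $|\partial_I^3\Theta|\le C\gamma^2a_I^3\Theta$. Moreover, $a_IB_2\le CK^2B_2/\sqrt N\le1$. By Taylor's formula at $X_I=0$, replacing $X_I$ by a Gaussian changes $\E\Theta$ by a factor $1+O(\gamma^2a_I^3)$. With $\delta=\max(|q|^2,N^{-1/3})$,
\[
\sum_Ia_I^3\le CN^{3/2}\big(K^3N^{-1/2}\big)^2\big(K^3N^{-1/2}+|q|^3\big)\le K^C\sqrt N\delta^{3/2}.
\]
Take $\gamma=N^{1/6}\delta^{-1/2}$. Then \eqref{cond} holds for $X$ with the additional error
\[
K^CN^{5/6}\delta^{1/2}\le\tfrac c2N|q|^2+K^{C'}N^{2/3}.
\]
Finally, for every $c'>0$, the sum of $e^{-c'N|q|^2}$ over all triples $(T,q,e)$ is at most $\sum_lN^{C(l+1)}e^{-c'K^2l/2}\le 2N^C$. Markov's inequality and a union bound finish the proof.
\end{proof}

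\begin{proof}[Proof of Proposition \ref{p.coarse}]
Lemma \ref{cost} with $b=0$ is (P3). Applied to model (R) with $S=p$, it gives (P1); in model (C) we again separate real and imaginary parts.

For (P4), let $L\le\Lambda\le N$ and $b=\sqrt{\Lambda/N}\,h$, with $h$ an independent standard Gaussian vector. W.v.h.p., $|b|^2\le C\Lambda$, and Lemma \ref{cost} gives $\sup_{\Delta(x)\le\Lambda}\la h,x\ra\le C\sqrt\Lambda$. By Fubini's theorem, w.v.h.p.\ in $X$, the median over $h$ of this supremum is at most $C\sqrt\Lambda$. By Gaussian concentration, so is its mean. Sudakov's inequality gives (P4) for this $\Lambda$, and it suffices to consider dyadic values. For $\Lambda\ge N$, (P4) is the volume bound on separated sets.

It remains to prove (P2) for $X\in\cL(B_2)$. Fix a small $\varrho>0$; the constants below do not depend on it. Let $\Xi(X)$ be the minimum of $\Delta(y)+\Delta(y')$ over all $y,y'\in\Sp$ with
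\begin{equation}\label{pairs}
\|y\|_\infty,\|y'\|_\infty\le4K/\sqrt N,\qquad\varrho/2\le|m(y)-m(y')|\le2\varrho .
\end{equation}
For $G$ we know (P1)--(P3). If $\Delta(y)+\Delta(y')\le\varrho^2N$, write $m(y')=m(y[v])$. The strong convexity in Lemma \ref{deriv} gives
\[
\Delta(y)+\Delta(y')\ge2\Delta(y[v/2])+c\varrho^2N\ge c\varrho^2N-2K^2 .
\]
So $\Xi(G)\ge c\varrho^2N$ w.v.h.p., and hence also in expectation. Approximate $\Xi$ by $-\gamma^{-1}\log\sum e^{-\gamma(\Delta(y)+\Delta(y'))}$, summed over a net, with $\gamma=N^{1/3}$. The third derivative in any entry is at most $\gamma^2K^CN^{-3(p-1)/2}$. Lindeberg's replacement gives $|\E\Xi(X)-\E\Xi(G)|\le K^CN^{2/3}$. The function $\Xi$ is concave and $2\beta$-Lipschitz. By Talagrand's inequality,
\begin{equation}\label{two}
\Xi(X)\ge c\varrho^2N\qquad\text{w.v.h.p.}
\end{equation}

Suppose that (P2) fails with $\eta=\varrho^3$. Then there are $x$ and a unit $v\in T_x$ with $\Delta(x)\le\varrho^3N$ and $\nabla^2\Delta(x)[v,v]\le\varrho^3N$. Choose the sign of $v$ so that the first derivative along $v$ is nonpositive. By (P1), the point $x'=x[\varrho v]$ has $\Delta(x')\le C\varrho^3N$. By (P3), $U(x)+U(x')\le C\varrho^3N$. Delete the coordinates of $x$ and $x'$ above $2K/\sqrt N$, and renormalize. The resulting points $y,y'$ lie within $C\varrho^{3/2}$ of $x,x'$, so they satisfy \eqref{pairs}. Write $m(y')=m(x'[v'])$. Then (P1) and (P3) give
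\[
\Delta(y')\le2\Delta(x')-\Delta(x'[-v'])+CN\|v'\|^2\le C\varrho^3N .
\]
The same holds for $y$. This contradicts \eqref{two} if $\varrho$ is small enough.
\end{proof}

\section{Fine Regime: Proof of Proposition \ref{p.fine}}\label{s.fine}

Let $X\in\cL(B')$, and let $L=N^\ell K^C$ be the level at which this class is known to be regular. We prove both parts together, using the notation
\[
(j,B,Y)=(3,1,G^{[K]})\ \text{ in part (i)},\qquad(j,B,Y)=(2,B_1,X^{[B_1]})\ \text{ in part (ii)}.
\]
In both cases $Y$ has exponent $0$. Let $\ell'$ be the exponent to be proved, and put $L'=N^{\ell'}K^{C_1}$ with $C_1$ large. We may assume that $KL'\le L$, since otherwise there is nothing to prove.

{\bf Step 1: a sum over critical points.} For a small constant $a>0$ and a large constant $\gamma$, let
\[
Z=1+\sum_{x:\,\nabla\Delta^a(x)=0}\chi\Big(\frac{\Delta^a(x)}{\eta N}\Big)e^{-\gamma\Delta^a(x)} .
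\]
By Lemma \ref{stab}, we may choose the constants and $L$ so that w.v.h.p.\ (P1)--(P4) continue to hold as any one entry ranges over $[-B',B']$. By Lemma \ref{deriv}, $Z$ is smooth along all these segments.

For $a\le\eta/2$, (P3) gives $\Delta^a\ge(\Delta-L)/2$ and $\Delta^a\ge\eta U/2-L$. By (P4), at most $e^{C\Lambda}$ of the points in the sum have $\Delta^a\le\Lambda$, for $\Lambda\ge L$. So for large $\gamma$, the points with $\Delta^a>L$ contribute $O(N^{-\infty})$ to $Z$ and its derivatives, and $\log Z\le CL$. The same argument for $Y$, at its own level $K^C$, gives
\begin{equation}\label{ZY}
\log Z(Y)\le L'\qquad\text{w.v.h.p.}
\end{equation}
The points with $\Delta^a\le L$ have $U\le CL$. Their weights $\mathsf p(x)=e^{-\gamma\Delta^a(x)}/Z$ sum to at most one. For $n\ge1$, let $\Phi_n=1-\chi(\log Z/L'-n)$, with $\Phi_n=1$ if $Z=\infty$. By \eqref{e.deriv} and H\"older's inequality, whenever (P1)--(P4) hold,
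\begin{equation}\label{dPhin}
|\partial_I^j\Phi_n|\le\frac C{L'}\,\mathbf 1\{\log Z\ge nL'\}\sum_{x:\,\Delta^a(x)\le L}\mathsf p(x)\,\omega_I(x)^j+O(N^{-\infty}).
\end{equation}

{\bf Step 2: the interpolation.} Put $f_B(t)=\max(B,|t|)^{-2p-1}$ and $\epsilon_B=B^{2-2p}$. Let $\nu_0$ be the symmetric probability measure of variance one that consists of the density $c(f_1+f_B/\epsilon_B)$ on $[-B',B']$ and of two atoms in $[-2,2]$. It exists for a small constant $c$, because the mass and the second moment of this density are $O(c)$. Let $\nu_I^X$ and $\nu_I^Y$ be the laws of $X_I$ and $Y_I$. Define
\[
\tilde\nu_I=(1-\epsilon_B)\nu_I^Y+\epsilon_B\nu_0,\qquad\nu_I^\tau=(1-\tau)\nu_I+\tau\tilde\nu_I,\quad0\le\tau\le1,
\]
where either $\nu_I=\nu_I^X$ for all $I$, or $\nu_I=\nu_I^Y$ for all $I$. These two paths of product measures lie in $\cL(B')$ and meet at $\tau=1$.

The signed measure $\varsigma_I=\tilde\nu_I-\nu_I$ annihilates polynomials of degree at most two. By the tail bounds and Lemma \ref{trunc},
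\[
|\varsigma_I|\big(\{|\xi|\ge t\}\big)\le C\epsilon_B\max(1,t)^{-2p}+C\max(B,t)^{-2p},\qquad t\ge0 .
\]
Taylor's formula with integral remainder gives $\int\phi\,\dd\varsigma_I=\int_{-B'}^{B'}\phi^{(j)}(t)k_I(t)\,\dd t$ for smooth $\phi$, where
\[
|k_I(t)|\le\int_{|\xi|\ge|t|}|\xi|^{j-1}\dd|\varsigma_I|\le C\epsilon_B\max(1,|t|)^jf_1(t)+C\max(B,|t|)^jf_B(t).
\]
Since $\nu_I^\tau\ge c\tau(\epsilon_Bf_1+f_B)\dd t$ on $[-B',B']$, the measure $|k_I|\dd t$ has a density $R_I$ with respect to $\nu_I^\tau$. It satisfies
\begin{equation}\label{RI}
0\le R_I\le C\tau^{-1}B'^{\,j},\qquad\int R_I\,\dd\nu_I^\tau\le CB^{j-2p}.
\end{equation}
Write $\E_\tau$ and $\PP_\tau$ for expectation and probability along either path. Then
\begin{equation}\label{flow}
\Big|\frac{\dd}{\dd\tau}\E_\tau\Phi_n\Big|\le\E_\tau\sum_IR_I(X_I)\,|\partial_I^j\Phi_n(X)|+O(N^{-\infty}),
\end{equation}
where the expectation on the right is restricted to tensors satisfying (P1)--(P4). All derivatives in \eqref{flow} are taken at the same tensor. In particular, the weights $\mathsf p(x)$ in \eqref{dPhin} do not depend on $I$.

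{\bf Step 3: summing over the entries.} By \eqref{RI} and Chernoff's bound, w.v.h.p., the sum of $R_I(X_I)$ over any subarray obtained by fixing $l$ of the $p$ indices is at most
\[
K\tau^{-1}\big(B^{j-2p}N^{p-l}+B'^{\,j}\big).
\]
Let $U(x)\le CL$ and $\delta=L/N\ge1/N$. Since $j\ge2$, we can write $(|x(i)|+N^{-1/2})^j\le C(K^jN^{-j/2}+b_i)$ with $b_i\ge0$ and $\sum_ib_i\le C\delta^{j/2}$. Expand the product defining $\omega_I^j$ according to the number $l$ of factors $b_i$. This gives
\begin{align*}
\sum_IR_I\,\omega_I(x)^j&\le\frac{K^C}\tau N^{j/2}\sum_{l=0}^p\delta^{jl/2}N^{-j(p-l)/2}\big(B^{j-2p}N^{p-l}+B'^{\,j}\big)\\
&\le\frac{K^C}\tau\Big(B^{j-2p}N^{j/2}\big(N^{1-j/2}+\delta^{j/2}\big)^p+\big(B'\sqrt N\delta^{p/2}\big)^j\Big).
\end{align*}
The second term in the bracket is at most $K^CN^{j\varpi}$. In part (i), the first is at most $K^C$, because $\delta\le K^CN^{-1/3}$ and $p\ge3$. In part (ii), it is at most $CNB_1^{-4}=CN^{1/5}$. So the sum is at most $\tau^{-1}K^CN^{\ell'}$, simultaneously for all such $x$.

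Let $\pi_n$ be the supremum of $\PP_\tau(\log Z\ge nL')$ over both paths. For $C_1$ large, \eqref{dPhin} and \eqref{flow} give
\[
\Big|\frac{\dd}{\dd\tau}\E_\tau\Phi_n\Big|\le\frac1\tau\big(K^{-2}\pi_n+O(N^{-\infty})\big).
\]
Integrate this over $\tau\ge N^{-\log N}$. On the remaining interval the law of the tensor changes by $O(N^{-\infty})$ in total variation. By \eqref{ZY}, $\E\Phi_n(Y)=O(N^{-\infty})$. Since $\Phi_n=1$ when $\log Z\ge(n+1)L'$, we obtain
\[
\pi_{n+1}\le K^{-1}\pi_n+O(N^{-\infty}).
\]
Iterating an arbitrary fixed number of times shows that $\log Z(X)\le KL'$ w.v.h.p.

{\bf Step 4: conclusion.} If $\min\Delta^a<0$, the minimizer appears in $Z$. Hence $\Delta\ge aU-KL'$ everywhere, which is (P3) at level $KL'$.

For (P4) it suffices to consider $KL'\le\Lambda\le L$. The bound on $Z$ shows that at most $e^{(\gamma+1)\Lambda}$ critical points of $\Delta^a$ have $\Delta^a\le\Lambda$. Let $\Delta(x)\le\Lambda$, and put $f(v)=\Delta^a(x[v])$. Then $f(0)\le\Lambda\le L$ and $f\ge-L$. By Lemma \ref{deriv}, for $\|v\|\le2\varrho_0$,
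\[
f(v)\ge2f(v/2)-f(0)+cN\|v\|^2\ge-3L+cN\|v\|^2 .
\]
So $f$ has a local minimum of value at most $\Lambda$ within distance $C\sqrt{L/N}=o(1)$ of the origin. Distinct points of a $\varrho$-separated subset of $\{\Delta\le\Lambda\}$ therefore give distinct critical points. This proves (P4) at level $KL'$. Properties (P1) and (P2) do not involve the level, so the proof is complete. \qed

\section{Further discussion}\label{s.disc}

\subsection{Fewer matrices}
Theorem \ref{main} does not cover $k=o(N)$, and in particular not the case $k=1$ of \cite{BC}. As $k/N\to0$, the first-order limit of $r$ tends to $\sqrt2$ and the gap in \eqref{gap} closes. Lemma \ref{deriv} would then have to be replaced by resolvent estimates near the spectral edge. It would be interesting to find the optimal tail condition in this whole range.

\subsection{The inner radius}
The analogue of the inner numerical radius is obtained by minimizing over $c$ in \eqref{field}. This is a min--max problem, and the top eigenvalue may be multiple at its solution. Our method does not apply to it.

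\subsection{Other complex models}
In model (C) we assumed that the real and imaginary parts of the entries are independent, because the interpolation in Section \ref{s.fine} is one-dimensional. We have also left out the injective norm of complex tensors. There the increment bound in \eqref{cov} fails in the directions of the phases, so a substitute for Lemma \ref{slep} is needed.

\end{document}
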